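\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eq}{\mathbf{e}_q}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[Modular roots of primes]{On the Distribution of Modular Roots of Primes at the P\'olya--Vinogradov Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a fixed $k\ge2$ and a squarefree modulus $q$, we prove a power saving bound for the discrepancy of the $k$th roots modulo $q$ of the primes $p\le P$ as soon as $P\ge q^{1/2+\varepsilon}$. For square roots modulo a prime, the previous range was $P\ge q^{13/22+\varepsilon}$. The underlying estimate for exponential sums over primes allows an arbitrary polynomial twist and also covers inhomogeneous Kloosterman sums.
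\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}
Let $q$ be a large squarefree integer, let $\Z_q$ be the residue ring modulo $q$, represented by $\{0,\ldots,q-1\}$, and let $\Z_q^*$ be its group of units. Given an integer $k\ge2$, consider the multiset of fractions
\begin{equation}\label{eq:points}
\{t/q:~t\in\Z_q^*,\ t^k\equiv p\pmod q,\ p\le P,\ p\text{ prime}\}.
\end{equation}
We denote by $\Gamma_{k,q}(P)$ its unnormalised discrepancy. This is the supremum, over intervals $J\subseteq[0,1)$, of the absolute difference between the number of points in $J$ and $|J|$ times the total number of points. Trivially $\Gamma_{k,q}(P)\le Pq^{o(1)}$. The problem is to save a power of $q$ for $P$ as small as possible. It is dual to the problem solved by Duke, Friedlander and Iwaniec~\cite{DFI}, where a quadratic congruence is fixed and the modulus runs over primes.

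For $k=2$ and prime $q$, the question was introduced by Dunn, Kerr, Shparlinski and Zaharescu~\cite[Theorem~1.10]{DKSZ}, who obtained a power saving for $P\ge q^{13/20+\varepsilon}$. Kerr, Shkredov, Shparlinski and Zaharescu~\cite[Theorem~2.3]{KSSZ} extended the range to
\begin{equation}\label{eq:old}
P\ge q^{13/22+\varepsilon},
\end{equation}
which appears to be the best result so far. Averages over $q$ are studied in~\cite{SSZ}, and roots of shifted primes in~\cite{ShXi}. For $k\ge3$ and prime $q$, the best range we know of is $P\ge q^{3/4+\varepsilon}$, from the general theorem of Fouvry, Kowalski and Michel~\cite{FKM} on trace functions.

If $p$ in~\eqref{eq:points} runs over all integers instead of primes, the P\'olya--Vinogradov completion method gives a power saving for $P\ge q^{1/2+\varepsilon}$. Here we show that the primes admit the same range.

To describe the relevant exponential sums, put $\e(z)=\exp(2\pi iz)$ and $\eq(z)=\e(z/q)$. We fix integers $k\ge1$ and $j$ with
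\begin{equation}\label{eq:jk}
j/k\notin\{0,1,2,\ldots\}
\end{equation}
and define
$$
K_h(n)=\sum_{\substack{t\in\Z_q^*\\ t^k=n}}\eq(ht^j),\qquad h,n\in\Z_q.
$$
In particular, $K_h(n)=0$ unless $n\in\Z_q^*$. For $j=1$ these are the Weyl sums attached to~\eqref{eq:points}. For $(j,k)=(1,2)$ and an odd prime $q$ they are normalised Sali\'e sums, see~\cite[Lemma~12.4]{IwKow}.

The choice $(j,k)=(-1,1)$ leads to Kloosterman sums over primes,
\begin{equation}\label{eq:Kloost}
\sum_{p\le P,\ p\nmid q}\eq(hp^{-1}+bp).
\end{equation}
For prime $q$, Bourgain~\cite{Bour} estimated these in the range $P\ge q^{1/2+\varepsilon}$. For $b=0$, Baker~\cite{Baker} extended this to a class of moduli containing the squarefree ones. For composite $q$ and $\gcd(bh,q)=1$, Korolev~\cite{Kor} obtained the range $P\ge q^{3/4+\varepsilon}$.

\subsection{Our results and approach}
Let $\cP_d$ be the set of real polynomials of degree at most $d$.

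\begin{theorem}\label{thm:main}
Fix integers $d,k\ge1$ and $j$ satisfying~\eqref{eq:jk}, and real numbers $0<\varepsilon\le1/2$ and $C\ge1$. If $q$ is squarefree and $q^{1/2+\varepsilon}\le P\le q^C$, then, uniformly over $a\in\Z_q^*$, $h\in\Z$ and $f\in\cP_d$,
$$
\sum_{p\le P}K_h(ap)\e(f(p))\ll\gcd(h,q)Pq^{-c(d)\varepsilon^3},
$$
where $c(d)>0$ depends only on $d$.
\end{theorem}

\begin{cor}\label{cor:disc}
There is an absolute constant $c>0$ such that, for any fixed $k\ge2$, $0<\varepsilon\le1/2$ and $C\ge1$, any squarefree $q$ and $q^{1/2+\varepsilon}\le P\le q^C$, we have
$$
\Gamma_{k,q}(P)\ll Pq^{-c\varepsilon^3}.
$$
\end{cor}

Thus the exponent $13/22$ in~\eqref{eq:old} becomes $1/2$, for roots of every order and for all squarefree moduli. As in~\cite{DKSZ,KSSZ}, the saving is measured against $P$; the number of points in~\eqref{eq:points} is discussed in Section~\ref{sec:rem}. For squarefree $q$, Theorem~\ref{thm:main} also lowers the exponent $3/4$ of~\cite{Kor} for the sums~\eqref{eq:Kloost} to $1/2$.

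The difficulty lies in bilinear sums with $K_h(mn)$, $m\le M$, $n\le N$, in which one variable is much shorter than the other. When $MN$ is close to $q^{1/2}$, the bound of~\cite[Corollary~2.1]{KSSZ} requires both $M$ and $N$ to be at least about $q^{1/6}$. In Lemma~\ref{lem:bilin} we obtain a power saving whenever
$$
M,N\ge q^\kappa\qquad\text{and}\qquad MN\ge q^{1/2+\kappa}
$$
for a fixed $\kappa>0$. This comes from a bound for additive energies of modular roots with arbitrarily many summands (Corollary~\ref{cor:energy}). The potential of such bounds was pointed out in~\cite[Section~1.1]{KSSZ}.

Our argument is modelled on the treatment of reciprocals by Bourgain~\cite{Bour} and by Bourgain and Garaev~\cite{BouGar}. In particular, the case $(j,k)=(-1,1)$ of Corollary~\ref{cor:energy} with prime $q$ is contained in~\cite[Theorem~1]{BouGar}. We use the shifts $n\mapsto n+uv$ of Vinogradov, Burgess and Karatsuba, which were applied to Kloosterman sums in~\cite{FrIw,HB}. We discretise polynomial phases on short progressions as in~\cite{Enflo,HBP}. What makes the method work for roots is Lemma~\ref{lem:zeros}, in which ramification takes over the role played by poles in the case of reciprocals. The proofs are elementary and do not use the Weil bound.

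\subsection{Notation}
The letters $p$ and $\ell$ denote primes, and $q$ is always squarefree. Constants implied by $O$ and $\ll$ may depend on the fixed parameters $d,j,k,r,\varepsilon,\kappa$ and $C$. We write $A\le Bq^{o(1)}$ if $A\ll_\nu Bq^\nu$ for every $\nu>0$, uniformly in all other variables. For $d\ge0$ we put
$$
D=d(d+3)/2.
$$
Given an integer $r\ge1$, we set $\sigma_i=1$ for $1\le i\le r$ and $\sigma_i=-1$ for $r<i\le2r$. The symbols $\varphi,\tau,\omega,\mu,\Lambda$ denote the usual arithmetic functions.

\section{Tools from algebra and number theory}

\subsection{Roots and fractions in residue classes}
For a fixed integer $m\ne0$, an element of $\Z_q^*$ has at most $|m|^{\omega(q)}\le q^{o(1)}$ roots of order $m$. Hence the subgroup of $k$th powers has index at most $q^{o(1)}$ in $\Z_q^*$, and
\begin{equation}\label{eq:triv}
|K_h(n)|\le q^{o(1)}.
\end{equation}
The substitution $t\mapsto wt$ gives
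\begin{equation}\label{eq:homog}
K_h(w^kn)=K_{hw^j}(n),\qquad w\in\Z_q^*.
\end{equation}
For real $U\ge1$ and a positive integer $Q\le q^2$, inclusion--exclusion gives
\begin{equation}\label{eq:coprime}
\begin{split}
\#\{u\le U:~\gcd(u,Q)=1\}&\ge\max\{1,\,U\varphi(Q)/Q-\tau(Q)\}\\
&\ge\frac{U\varphi(Q)}{2Q\tau(Q)}\ge Uq^{-o(1)}.
\end{split}
\end{equation}

We also need a standard fact about primitive lattice points.

\begin{lemma}\label{lem:frac}
Let $N,U\ge1$ and $x\in\Z_q$. There are at most $1+4NU/q$ pairs of coprime integers $(n,u)$ with $|n|\le N$, $1\le u\le U$ and $n\equiv xu\pmod q$.
\end{lemma}

\begin{proof}
Order the pairs by the ratios $n/u$, which are distinct. Two consecutive pairs $(n,u)$ and $(n',u')$ form with the origin a triangle of area $|nu'-n'u|/2\ge q/2$, since $nu'-n'u$ is a nonzero multiple of $q$. These triangles have disjoint interiors and lie in $[-N,N]\times[0,U]$.
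\end{proof}

\subsection{Vanishing sums of shifted roots}
For a prime $\ell$ and $\vv=(v_1,\ldots,v_{2r})\in\Z^{2r}$, let $\cZ_\ell(\vv)$ be the set of $x\in\F_\ell$ for which the system
$$
y_i^k=x+v_i\quad(1\le i\le2r),\qquad\sum_{i=1}^{2r}\sigma_iy_i^j=0
$$
has a solution in nonzero elements $y_i$ of the algebraic closure $\overline{\F}_\ell$.

\begin{lemma}\label{lem:zeros}
Suppose that for some $s$ we have $v_s\not\equiv v_i\pmod\ell$ for all $i\ne s$. Then $\#\cZ_\ell(\vv)\le B$, where $B\ge1$ depends only on $j,k,r$.
\end{lemma}

\begin{proof}
If $\ell\mid k$ then $\#\cZ_\ell(\vv)\le k$. Otherwise the group $\Omega$ of $k$th roots of unity in $\overline{\F}_\ell$ is cyclic of order $k$. We eliminate the roots by taking a norm, a device also used in~\cite{KSSZ}. The Laurent polynomial
$$
\Phi(Y_1,\ldots,Y_{2r})=\prod_{\zeta_1,\ldots,\zeta_{2r}\in\Omega}\ \sum_{i=1}^{2r}\sigma_i(\zeta_iY_i)^j
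$$
is unchanged when any one variable is multiplied by an element of $\Omega$. Thus $\Phi=\Psi(Y_1^k,\ldots,Y_{2r}^k)$ for a Laurent polynomial $\Psi$ whose exponents are at most $|j|k^{2r}$ in absolute value. The rational function
$$
R(X)=\Psi(X+v_1,\ldots,X+v_{2r})
$$
has degree $O(1)$. It is regular and vanishes at every $x\in\cZ_\ell(\vv)$. It therefore suffices to show that $R\ne0$.

Substitute $X=Y^k-v_s$ and work in the field $\overline{\F}_\ell((Y))$. For $i\ne s$, the element $X+v_i=(v_i-v_s)+Y^k$ is a unit of the ring $\overline{\F}_\ell[[Y^k]]$. Since $\ell\nmid k$, Hensel's lemma gives a unit $z_i$ of this ring with $z_i^k=X+v_i$. Put $z_s=Y$. Then
$$
R(Y^k-v_s)=\Phi(z_1,\ldots,z_{2r}).
$$
Each factor on the right is the sum of a nonzero constant times $Y^j$ and an element of $\overline{\F}_\ell[[Y^k]]$. By~\eqref{eq:jk}, $Y^j\notin\overline{\F}_\ell[[Y^k]]$. So no factor vanishes, and $R\ne0$.
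\end{proof}

We call $\vv\in\Z^{2r}$ \emph{nondiagonal} if one of its coordinates differs from all the others. For an integer $V\ge1$ and $x\in\Z_q$, let $Z_V(x)$ be the number of nondiagonal $\vv\in\{1,\ldots,V\}^{2r}$ such that $x\bmod\ell$ belongs to $\cZ_\ell(\vv)$ for every $\ell\mid q$.

\begin{lemma}\label{lem:Z}
We have
$$
\sum_{x\in\Z_q}Z_V(x)\le V^{2r}q^{o(1)}.
$$
\end{lemma}

\begin{proof}
Suppose that $v_s$ differs from all other coordinates of $\vv$. We use Lemma~\ref{lem:zeros} for the primes $\ell\mid q$ not dividing $\prod_{i\ne s}(v_s-v_i)$, and the bound $\#\cZ_\ell(\vv)\le\ell$ for the rest. By the Chinese remainder theorem, $\vv$ is counted for at most
$$
B^{\omega(q)}\prod_{i\ne s}\gcd(v_s-v_i,q)
$$
values of $x$. Since $\sum_{w=1}^V\gcd(w,q)\le V\tau(q)$, the sum over $s$ and $\vv$ is at most $2rB^{\omega(q)}V(2V\tau(q))^{2r-1}$.
\end{proof}

\subsection{The Vaughan identity and the Erd\H{o}s--Tur\'an inequality}
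For an arithmetic function $g$, let $g_{\le W}$ and $g_{>W}$ be its restrictions to $n\le W$ and $n>W$. Let $*$ denote Dirichlet convolution. The following is Vaughan's identity, see~\cite[Section~13.4]{IwKow}.

\begin{lemma}\label{lem:Vau}
For any $W\ge1$,
$$
\Lambda=\Lambda_{\le W}+\mu_{\le W}*\log-\mu_{\le W}*\Lambda_{\le W}*1+\Lambda_{>W}*\mu_{>W}*1.
$$
\end{lemma}

We pass from exponential sums to discrepancy by means of~\cite[Theorem~1.21]{DrTi}.

\begin{lemma}\label{lem:ET}
For any integer $H\ge1$, the unnormalised discrepancy of $\xi_1,\ldots,\xi_L\in[0,1)$ is
$$
O\left(\frac LH+\sum_{h=1}^H\frac1h\left|\sum_{i=1}^L\e(h\xi_i)\right|\right).
$$
\end{lemma}

\section{Exponential sums}

\subsection{Single sums}
All our estimates rest on the following moment bound for very short sums.

\begin{lemma}\label{lem:short}
Fix $d\ge0$ and $r\ge1$. For any integer $V\ge1$, any $g\in\Z_q^*$, $x\in\Z_q$ and complex numbers $b_v$ with $|b_v|\le1$,
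$$
\sum_{\lambda\in\Z_q}\sup_{f\in\cP_d}\left|\sum_{v=1}^Vb_vK_\lambda(g(x+v))\e(f(v))\right|^{2r}\le q^{1+o(1)}V^D\left(V^r+Z_V(x)\right).
$$
\end{lemma}

\begin{proof}
First take a single polynomial $f$, independent of $\lambda$. Expanding the power and summing over $\lambda$, we get at most $q$ times the number of solutions of
$$
t_i^k=g(x+v_i)\quad(1\le i\le2r),\qquad\sum_{i=1}^{2r}\sigma_it_i^j=0,
$$
with $1\le v_i\le V$ and $t_i\in\Z_q^*$. Each $\vv$ occurs in at most $q^{o(1)}$ solutions.

A vector that is not nondiagonal has at most $r$ distinct coordinates, so there are $O(V^r)$ such vectors. Suppose that a nondiagonal $\vv$ occurs, and let $\ell\mid q$. Reducing modulo $\ell$ and dividing all $t_i$ by one $k$th root of $g$ in $\overline{\F}_\ell$, we see that $x\bmod\ell\in\cZ_\ell(\vv)$. So at most $Z_V(x)$ nondiagonal vectors occur. The moment for a single $f$ is therefore at most $q^{1+o(1)}(V^r+Z_V(x))$.

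To handle the supremum, we may discard the constant term of $f$ and assume that its other coefficients lie in $[0,1)$. For $1\le i\le d$, round the coefficient of degree $i$ down to a multiple of $V^{-i-1}$. This changes each $f(v)$ by at most $d/V$, so by~\eqref{eq:triv} it changes the sum over $v$ by at most $q^{o(1)}$. There are $V^D$ rounded polynomials. Adding up the previous bound over all of them proves the lemma.
\end{proof}

For $0<\kappa\le1/2$ we define
\begin{equation}\label{eq:r}
r_\kappa=\lceil2(D+1)/\kappa\rceil\qquad\text{and}\qquad\eta_\kappa=\frac{\kappa}{4r_\kappa^2}.
\end{equation}

\begin{lemma}\label{lem:single}
Fix $d\ge0$ and $0<\kappa\le1/2$. For any set $\cI$ of $N\ge q^{1/2+\kappa}$ consecutive integers and any $g\in\Z_q^*$, $h\in\Z$, $f\in\cP_d$,
$$
\left|\sum_{n\in\cI}K_h(gn)\e(f(n))\right|\le\gcd(h,q)Nq^{-\eta_\kappa+o(1)}.
$$
\end{lemma}

\begin{proof}
Put $r=r_\kappa$ and $V=\lceil q^{1/r}\rceil$, so that $V^{D+1}\ll q^{\kappa/2}$. By~\eqref{eq:coprime} and the pigeonhole principle, there is a set $\cU$ of $U\ge q^{1/2-o(1)}$ positive integers $u\le q^{1/2}$ lying in one coset of the $k$th powers in $\Z_q^*$. Write $u\equiv g_0w_u^k\pmod q$ for $u\in\cU$.

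Shifting $\cI$ by $uv$, where $u\in\cU$ and $1\le v\le V$, changes our sum by at most $Vq^{1/2+o(1)}\le Nq^{-\kappa/2+o(1)}$. It is thus enough to bound
$$
S=\frac1{UV}\sum_{n\in\cI}\sum_{u\in\cU}\sum_{v=1}^VK_h(g(n+uv))\e(f(n+uv)).
$$
By~\eqref{eq:homog}, the inner sum has absolute value at most $H(hw_u^j,nu^{-1})$, where
$$
H(\lambda,x)=\sup_{F\in\cP_d}\left|\sum_{v=1}^VK_\lambda(gg_0(x+v))\e(F(v))\right|.
$$
Lemmas~\ref{lem:Z} and~\ref{lem:short}, together with $V^r\ge q$, give
$$
\sum_{\lambda,x\in\Z_q}H(\lambda,x)^{2r}\le q^{1+o(1)}V^D(qV^r+V^{2r})\le q^{1+o(1)}V^{D+2r}.
$$

A given value of $hw_u^j$ allows at most $\gcd(h,q)$ values of $w_u^j$, and hence at most $\gcd(h,q)q^{o(1)}$ values of $u$. Once $u$ is known, a given value of $nu^{-1}$ allows at most $1+N/q$ values of $n$. H\"older's inequality now yields
\begin{align*}
|S|^{2r}&\le(UV)^{-2r}(NU)^{2r-1}\gcd(h,q)(1+N/q)q^{1+o(1)}V^{D+2r}\\
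&\le\gcd(h,q)N^{2r}\left(N^{-1}+q^{-1}\right)V^Dq^{1/2+o(1)}\\
&\le\gcd(h,q)N^{2r}q^{-\kappa/2+o(1)}.
\end{align*}
Since $\kappa/(4r)\ge\eta_\kappa$, the result follows.
\end{proof}

\subsection{Mean values and additive energy}
For $g\in\Z_q^*$ and a positive integer $N$, put
$$
G_d(\lambda;g,N)=\sup_{f\in\cP_d}\left|\sum_{m=1}^NK_\lambda(gm)\e(f(m))\right|.
$$

\begin{lemma}\label{lem:mean}
Fix $d\ge0$ and $r\ge1$. Let $N\le q$ and $N_0=\min\{N,q^{1/2}\}$. Then
$$
\frac1q\sum_{\lambda\in\Z_q}G_d(\lambda;g,N)^{2r}\le N^{2r}N_0^{-2(r-D)/(r+1)}q^{o(1)}.
$$
\end{lemma}

\begin{proof}
Let $V=\lfloor N_0^{2/(r+1)}\rfloor$ and $U=N/V\ge1$. For $1\le m\le N$, let $A(m)$ be the number of positive integers $u\le U$ coprime to $mq$. Let $A$ be the least of these numbers. By~\eqref{eq:coprime}, $A\ge Uq^{-o(1)}$. Put $b(m)=A/A(m)$ for $1\le m\le N$, and $b(m)=0$ for all other integers $m$. Finally, let
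$$
\cR=\{(n,u)\in\Z^2:~|n|\le N,\ 1\le u\le U,\ \gcd(u,nq)=1\},
$$
so that $\#\cR\le3NU$.

Every integer $m$ with $1\le m\le N$ has exactly $VA(m)$ representations $m=n+uv$ with $(n,u)\in\cR$ and $1\le v\le V$. Indeed, $\gcd(u,nq)=1$ is equivalent to $\gcd(u,mq)=1$, and $|m-uv|\le N$ holds automatically. Therefore
\begin{align*}
&\sum_{m=1}^NK_\lambda(gm)\e(f(m))\\
&\quad=\frac1{AV}\sum_{(n,u)\in\cR}\sum_{v=1}^Vb(n+uv)K_\lambda\left(gu(nu^{-1}+v)\right)\e(f(n+uv)).
\end{align*}
The weights $b(n+uv)$ lie in $[0,1]$ and do not depend on $\lambda$. By H\"older's inequality, and Lemma~\ref{lem:short} applied to each pair $(n,u)$,
$$
\frac1q\sum_{\lambda\in\Z_q}G_d(\lambda;g,N)^{2r}\le\frac{(NU)^{2r-1}}{(UV)^{2r}}V^Dq^{o(1)}\sum_{(n,u)\in\cR}\left(V^r+Z_V(nu^{-1})\right).
$$
By Lemmas~\ref{lem:frac} and~\ref{lem:Z}, the last sum is at most
$$
\left(NUV^r+(1+NU/q)V^{2r}\right)q^{o(1)}.
$$
As $NU=N^2/V$, we arrive at the bound
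$$
N^{2r}V^D\left(V^{-r}+VN^{-2}+q^{-1}\right)q^{o(1)}.
$$
Each of the three terms in brackets is $O\bigl(N_0^{-2r/(r+1)}\bigr)$, and $V^D\le N_0^{2D/(r+1)}$.
\end{proof}

Let $T_r(g,N)$ be the number of solutions of
$$
t_1^j+\ldots+t_r^j=t_{r+1}^j+\ldots+t_{2r}^j,\qquad t_i\in\Z_q^*,\quad t_i^k\in\{g,2g,\ldots,Ng\}.
$$
For $N\le q$, orthogonality shows that this is the mean value in Lemma~\ref{lem:mean} with $d=0$. Hence we have the following bound.

\begin{cor}\label{cor:energy}
For a fixed $r\ge1$, any $N\le q$ and $g\in\Z_q^*$,
$$
T_r(g,N)\le N^{2r}\min\{N,q^{1/2}\}^{-2r/(r+1)}q^{o(1)}.
$$
\end{cor}

For example, $T_2(g,N)\le N^{8/3}q^{o(1)}$ for $N\le q^{1/2}$ and every fixed $k$. For $j=1$, $k\ge3$ and prime $q$, the exponent given by~\cite[Theorem~1.4]{KSSZ} is $3-1/(7\cdot2^{k-1}-9)$, although that result applies to all sets of small doubling. For $j=1$ and $k=r=2$, the bound of~\cite[Theorem~1.1]{KSSZ} is stronger than ours in this range. What matters below is that $2r/(r+1)\to2$ as $r\to\infty$.

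\subsection{Bilinear sums}
We can now treat bilinear sums in which one variable is very short.

\begin{lemma}\label{lem:bilin}
Fix $d\ge0$ and $0<\kappa\le1/2$. Let $M,N\ge q^\kappa$ be integers with $MN\ge q^{1/2+\kappa}$. For any $a\in\Z_q^*$, $h\in\Z$, polynomials $f_1,\ldots,f_M\in\cP_d$ and complex numbers with $|\alpha_m|,|\beta_n|\le1$,
$$
\left|\sum_{m=1}^M\sum_{n=1}^N\alpha_m\beta_nK_h(amn)\e(f_m(n))\right|\le\gcd(h,q)MNq^{-\eta_\kappa+o(1)}.
$$
\end{lemma}

\begin{proof}
If $N>q$, extend $\beta_n$ by zeros and split the range of $n$ into at most $2N/q$ blocks of length $q$. Translating a block by a multiple of $q$ gives a sum of the same form with $N=q$, and the hypotheses still hold. The same applies to $M$. So we assume that $M,N\le q$.

Put
$$
r=r_\kappa,\quad\vartheta=\frac{2(r-D)}{r+1},\quad M_0=\min\{M,q^{1/2}\},\quad N_0=\min\{N,q^{1/2}\}.
$$
The hypotheses give $M_0N_0\ge q^{1/2+\kappa}$. By~\eqref{eq:r},
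$$
\vartheta(1/2+\kappa)=1+2\kappa-(1+2\kappa)\frac{D+1}{r+1}\ge1+\kappa.
$$
Hence
\begin{equation}\label{eq:gain}
q(M_0N_0)^{-\vartheta}\le q^{-\kappa}.
\end{equation}

Only $m$ coprime to $q$ contribute. At the cost of a factor $q^{o(1)}$, we restrict $m$ to the set $\cM$ of those $m\le M$ lying in one coset of the $k$th powers. Write $m\equiv gs_m^k\pmod q$ for $m\in\cM$. By~\eqref{eq:homog}, the restricted sum is
$$
S=\sum_{n=1}^N\beta_n\sum_{\substack{t\in\Z_q^*\\ t^k=agn}}\ \sum_{m\in\cM}\alpha_m\eq(hs_m^jt^j)\e(f_m(n)).
$$
There are at most $Nq^{o(1)}$ pairs $(n,t)$. We apply H\"older's inequality to the sum over these pairs, expand the $2r$th power of the sum over $m$, and move the sum over $(n,t)$ inside. As $\sum_i\sigma_if_{m_i}\in\cP_d$, we obtain
\begin{equation}\label{eq:S}
|S|^{2r}\le N^{2r-1}q^{o(1)}\sum_{\lambda\in\Z_q}\rho(\lambda)G_d(\lambda;ag,N),
\end{equation}
where $\rho(\lambda)$ counts the $(m_1,\ldots,m_{2r})\in\cM^{2r}$ with $h\sum_i\sigma_is_{m_i}^j=\lambda$.

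Clearly $\sum_\lambda\rho(\lambda)\le M^{2r}$. The elements $s_m$ are distinct and belong to
$$
\cS=\{s\in\Z_q^*:~s^k\in\{g^{-1},2g^{-1},\ldots,Mg^{-1}\}\}.
$$
The map $\xi\mapsto h\xi$ on $\Z_q$ has fibres of size at most $\gcd(h,q)$. So orthogonality and Corollary~\ref{cor:energy} give
\begin{align*}
\rho(\lambda)\le\frac1q\sum_{\xi\in\Z_q}\left|\sum_{s\in\cS}\eq(\xi hs^j)\right|^{2r}&\le\gcd(h,q)T_r(g^{-1},M)\\
&\le\gcd(h,q)M^{2r}M_0^{-\vartheta}q^{o(1)}.
\end{align*}
By H\"older's inequality and Lemma~\ref{lem:mean},
\begin{align*}
\left(\sum_\lambda\rho(\lambda)G_d(\lambda;ag,N)\right)^{2r}&\le M^{2r(2r-1)}\max_\lambda\rho(\lambda)\sum_\lambda G_d(\lambda;ag,N)^{2r}\\
&\le\gcd(h,q)M^{4r^2}N^{2r}(M_0N_0)^{-\vartheta}q^{1+o(1)}.
\end{align*}
Together with~\eqref{eq:gain} and~\eqref{eq:S}, this gives
$$
|S|^{4r^2}\le\gcd(h,q)(MN)^{4r^2}q^{-\kappa+o(1)},
$$
which implies the stated bound.
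\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:disc}}

\subsection{Preliminaries}
Put
$$
\kappa=\varepsilon/5,\qquad\eta=\eta_\kappa,\qquad W=q^\kappa,\qquad F(n)=K_h(an)\e(f(n)).
$$
We show that, uniformly for $X\le P$,
\begin{equation}\label{eq:goal}
\left|\sum_{n\le X}\Lambda(n)F(n)\right|\le\gcd(h,q)Pq^{-\eta+o(1)}.
\end{equation}
Since $\eta\le\kappa$, this follows from~\eqref{eq:triv} when $X\le P/W$. We may therefore assume that
\begin{equation}\label{eq:X}
X\ge q^{1/2+4\kappa}.
\end{equation}
As $X\le q^C$, logarithms and divisor functions of integers up to $X$ are at most $q^{o(1)}$.

We decompose $\Lambda$ by Lemma~\ref{lem:Vau}. The first term contributes at most $Wq^{o(1)}$, which is admissible in~\eqref{eq:goal}.

\subsection{Sums with a long smooth variable}
After removing the logarithm by partial summation, we see that the second and third terms contribute at most
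\begin{equation}\label{eq:typeI}
q^{o(1)}\sum_{\substack{m\le W^2\\ \gcd(m,q)=1}}\ \max_{N\le X/m}\left|\sum_{n=1}^NF(mn)\right|.
\end{equation}
If $N\ge q^{1/2+\kappa}$, we apply Lemma~\ref{lem:single} with $g=am$. Otherwise, by~\eqref{eq:triv} and~\eqref{eq:X}, the inner sum is at most
$$
q^{1/2+\kappa+o(1)}\le(X/m)q^{-\kappa+o(1)}.
$$
In both cases it is at most $\gcd(h,q)(X/m)q^{-\eta+o(1)}$. Summing over $m$ shows that~\eqref{eq:typeI} is admissible.

\subsection{Bilinear terms}
The last term contributes
$$
\sum_{\substack{m,n>W\\ mn\le X}}\Lambda(m)\gamma(n)F(mn),\qquad\gamma=\mu_{>W}*1,\quad|\gamma(n)|\le\tau(n).
$$
We split this into $O((\log X)^2)$ sums over $M/2<m\le M$ and $N/2<n\le N$, where $M,N>W$ are powers of $2$ and $MN<4X$. If $MN<q^{1/2+\kappa}$, the trivial bound is admissible by~\eqref{eq:X}.

Now let $MN\ge q^{1/2+\kappa}$. The indicator function of the condition $mn\le X$ equals
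$$
\int_0^1\e(\xi mn)E(\xi)\,d\xi,\qquad E(\xi)=\sum_{1\le l\le X}\e(-\xi l),
$$
and $\int_0^1|E(\xi)|\,d\xi\ll\log X$. Since $d\ge1$, the polynomials $f_m(Y)=f(mY)+\xi mY$ belong to $\cP_d$. Applying Lemma~\ref{lem:bilin} for each $\xi$ gives the bound $\gcd(h,q)Xq^{-\eta+o(1)}$. This proves~\eqref{eq:goal}.

\subsection{Concluding the proofs}
Higher powers of primes contribute at most $P^{1/2}q^{o(1)}\le Pq^{-1/4+o(1)}$ to the sum in~\eqref{eq:goal}. Removing them and summing by parts, we obtain
$$
\left|\sum_{p\le P}F(p)\right|\le\gcd(h,q)Pq^{-\eta+o(1)}.
$$
By~\eqref{eq:r}, $r_\kappa\le11(D+1)/\varepsilon$, so $\eta\ge\varepsilon^3/(2420(D+1)^2)$. Theorem~\ref{thm:main} follows with $c(d)=1/(2500(D+1)^2)$.

For Corollary~\ref{cor:disc} we take $j=a=d=1$ and $f=0$. Then~\eqref{eq:jk} holds because $k\ge2$. The multiset~\eqref{eq:points} has at most $Pq^{o(1)}$ points, and
$$
\sum_{h=1}^q\frac{\gcd(h,q)}h\le\tau(q)(1+\log q).
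$$
Lemma~\ref{lem:ET} with $H=q$ and Theorem~\ref{thm:main} now give the result with $c=c(1)/2$.

\section{Remarks}\label{sec:rem}

The number of points in~\eqref{eq:points} is
$$
\sum_{\chi^k=\chi_0}\ \sum_{p\le P}\chi(p),
$$
where $\chi$ runs over Dirichlet characters modulo $q$ and $\chi_0$ is the principal one. Corollary~\ref{cor:disc} gives equidistribution of these points whenever their number is at least $Pq^{-o(1)}$; the same proviso appears in~\cite{DKSZ}. If all Dirichlet $L$-functions are free of zeros in some fixed half-plane $\operatorname{Re}s>\sigma$ with $\sigma<1$, then this number is asymptotic to $\pi(P)$ throughout our range. Such a half-plane has been announced in recent preprints of OpenAI, as reported in~\cite{Ye}. None of our proofs depends on it.

We do not claim that the exponent $1/2$ is the true limit, and one expects cancellation for much smaller $P$. However, for a general prime $q$ we know of no power saving below $q^{1/2}$ even for the sum of $K_h(n)$ over all integers $n\le P$. Sums of this kind occur in~\eqref{eq:typeI} with $m=1$.

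The assumption that $q$ is squarefree matters mainly in Lemma~\ref{lem:Z}. Modulo a prime power, a multiple zero of the function $R$ from the proof of Lemma~\ref{lem:zeros} may have many lifts. It would be interesting to overcome this, since Kloosterman sums modulo the square of a prime are essentially sums $K_h(n)$ with $(j,k)=(1,2)$.

Finally, the relation~\eqref{eq:homog} is essential in Lemma~\ref{lem:bilin}. It has no analogue for the roots of shifted primes studied in~\cite{ShXi}, so our argument does not apply to them.

\end{document}
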